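\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\Rc}{\mathsf{Rc}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Topological singularities of noncollapsed Ricci limits]{The sharp size of topological singularities\\ of noncollapsed Ricci limit spaces}
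\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bru\`e, Pigati and Semola proved that the tangent cones at any point of a four-dimensional noncollapsed Ricci limit space are all homeomorphic, with spherical cross-section outside a set of dimension zero. We determine how far this regularity extends.
\begin{itemize}
\item[(i)] For every $n\ge5$, the points with non-homeomorphic tangent cones can form a set of Hausdorff dimension $n-2$. This disproves a conjecture of Colding and Naber, which predicts dimension at most $n-5$.
\item[(ii)] For every $n\ge4$, the non-manifold points can form a set of positive $\haus^{n-2}$-measure. This disproves the codimension four conjecture of Cheeger, Colding and Tian for lower Ricci bounds, and its codimension three version due to Naber.
\item[(iii)] For $n=4$, the points with non-spherical cross-section can accumulate on a set of positive $\haus^2$-measure. This disproves the discreteness conjecture of Bru\`e, Pigati and Semola.
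\end{itemize}
In each case the dimension is the largest possible. All the examples are limits of closed manifolds with nonnegative Ricci curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{noncollapsed Ricci limit space} $(X^n,\dist)$ is a pointed Gromov--Hausdorff limit of complete manifolds $(M_i^n,g_i,p_i)$ such that
\[
\Ric_{g_i}\ge-(n-1)\,,\qquad \mathrm{vol}_{g_i}(B_1(p_i))\ge v>0\,.
\]
By the work of Cheeger and Colding \cite{CC}, the tangent cones of $X$ are metric cones. The stratum $\mathcal S^k$, where no tangent cone splits $\R^{k+1}$, has Hausdorff dimension at most $k$, and outside $\mathcal S^{n-2}$ every tangent cone is $\R^n$. Cheeger, Jiang and Naber \cite{CJN} proved that $\mathcal S^k$ is $k$-rectifiable and that the tangent cone is unique at $\haus^{n-2}$-almost every point. They also showed that $X$ is a manifold outside a closed set of locally finite $\haus^{n-2}$-measure.

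Let $\mathcal{NH}(X)$ be the set of points with two non-homeomorphic tangent cones. Let $\mathcal S_{\rm top}(X)$ be the closed set of points with no neighbourhood homeomorphic to $\R^n$. The results just recalled give
\begin{equation}\label{eq:upper}
\haus^{n-2}(\mathcal{NH}(X))=0\,,\qquad \haus^{n-2}(\mathcal S_{\rm top}(X)\cap B_1(p))<\infty\quad\text{for all }p\in X\,.
\end{equation}
Both sets were conjectured to be much smaller. We show that the exponent $n-2$ in \eqref{eq:upper} is optimal in every dimension in which the set in question can be nonempty.

We say that closed manifolds converge \emph{without collapse} if they converge in the Gromov--Hausdorff sense with diameters bounded above and volumes bounded away from zero. We write $S^k_\lambda$ for the round sphere of radius $\lambda$.

\subsection{Non-homeomorphic tangent cones}

Colding and Naber found a five-dimensional limit with a point in $\mathcal{NH}(X)$. They conjectured that $\dim_{\haus}\mathcal{NH}(X)\le n-5$ in general \cite[Conjecture 1.2]{CN}; see also \cite[Conjecture 2.9]{Naber}. The main theorem of Bru\`e, Pigati and Semola \cite[Theorem 1.1]{BPS} confirms this for $n=4$, where $\mathcal{NH}(X)=\emptyset$. For $n\ge5$ they showed that $\mathcal{NH}(X)$ contains no point at which all tangent cones split $\R^{n-4}$ \cite[Theorem 1.4]{BPS}. Our first result settles all the remaining dimensions.

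\begin{theorem}[Non-homeomorphic tangent cones]\label{thm:NH}
Let $n\ge5$. There are smooth metrics on $S^n$ with $\Ric\ge0$ that converge without collapse to a space $X$ with the following property. At every point of a compact set $E\subset X$ of Hausdorff dimension $n-2$, one tangent cone is homeomorphic to $\R^n$ and another one is not a topological manifold. In particular, $\dim_{\haus}\mathcal{NH}(X)=n-2$.
\end{theorem}

Theorem \ref{thm:NH} follows from a general realization result. Colding and Naber \cite[Theorem 1.1]{CN} realize a family of cross-sections at a single point. For families that contain a round sphere, we do so simultaneously at all points of a set of maximal dimension.

\begin{theorem}[Prescribed tangent cones]\label{thm:realize}
Let $n\ge3$. Let $(h_\xi)_{\xi\in[0,1)}$ be a smooth path of metrics on $S^{n-1}$ with constant volume and $\Ric_{h_\xi}\ge n-2$, such that $h_0$ is round of radius $\lambda<1$. Then there are smooth metrics on $S^n$ with $\Ric\ge0$ converging without collapse to a space $X$, and a compact set $E\subset X$ with $\dim_{\haus}E=n-2$, for which the following holds. If $Z$ belongs to the Gromov--Hausdorff closure of $\{(S^{n-1},h_\xi)\}$, then $C(Z)$ is a tangent cone at every point of $E$.
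\end{theorem}

\subsection{The non-manifold set}

For $n\le3$ the set $\mathcal S_{\rm top}(X)$ is empty; see \cite{ST} and \cite{BPS}. For $n\ge4$ it was conjectured to have codimension at least four. This goes back to \cite[Conjecture 0.7]{CC} and \cite[Remark 1.19]{CCT}, and we refer to \cite[Section 1]{BPS} for a discussion. Naber \cite[Conjecture 2.4]{Naber} proposed the weaker bound of codimension three. Both conjectures fail, even when the tangent cones are as simple as possible.

\begin{theorem}[Non-manifold set]\label{thm:top}
Let $n\ge4$. There are closed $n$-manifolds with $\Ric\ge0$ converging without collapse to a space $X$ such that:
\begin{itemize}
\item[(i)] at each $x\in X$ the tangent cone is unique and isometric to $\R^{n-2}\times C(S^1_{\beta(x)})$ for some $\beta(x)\in(0,1]$;
\item[(ii)] $\haus^{n-2}(\mathcal S_{\rm top}(X))>0$.
\end{itemize}
\end{theorem}

By (i), the stratum $\mathcal S^{n-3}$ is empty and every tangent cone is homeomorphic to $\R^n$. In dimension three, the latter condition implies that a noncollapsed $\mathrm{RCD}$ space is a manifold \cite[Theorem 1.8]{BPS}. In higher dimensions, we see that it does not lower the dimension of $\mathcal S_{\rm top}(X)$ at all.

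\subsection{Exceptional points in dimension four}

Let $n=4$. By \cite[Theorem 1.1]{BPS}, the cross-sections at $x$ are homeomorphic to a fixed space form $S^3/\Gamma_x$. The exceptional set $\mathcal E(X):=\{x:\Gamma_x\neq1\}$ is contained in $\mathcal S^0$, so it is countable. It is conjectured in \cite[Section 1.6]{BPS} that $\mathcal E(X)$ is discrete.

\begin{theorem}[Exceptional points]\label{thm:4d}
There are closed $4$-manifolds with $\Ric\ge0$ converging without collapse to a compact space $X$ in which infinitely many points have tangent cone $C(\mathbb{RP}^3)$. The accumulation points of these points form a set of positive $\haus^2$-measure.
\end{theorem}

\begin{remark}
Theorem \ref{thm:4d} is sharp. The volume density is at most $1/2$ on $\mathcal E(X)$, and hence on its closure. This closure therefore has locally finite $\haus^2$-measure by \cite{CJN}.

In \cite[Section 1.6]{BPS} it is also suggested that, in every dimension, the points where some cross-section is not a sphere should form an $(n-4)$-rectifiable set of locally finite $\haus^{n-4}$-measure. By Theorem \ref{thm:NH}, this set can have dimension $n-2$ for every $n\ge5$.
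\end{remark}

\subsection{Strategy of proof}

All the examples are obtained by inserting small bubbles along an \emph{edge}, that is, a codimension two singularity modelled on $\R^{n-2}\times C(S^1_\beta)$. This model splits off lines, so there is no positive curvature available to pay for a gluing. We get around this in three steps.

First, let $\rho$ be the distance from the edge. A perturbation of the metric of size $\rho^\alpha$ produces Ricci curvature of size $\rho^{\alpha-2}$, for any $\alpha\in(0,1)$. This absorbs the errors of size $1/\rho$ that appear when the angle varies along the edge. It also shows that our singular metrics are limits of smooth ones (Section \ref{sec:edges}).

Second, we connect a round cone to the edge model by letting the angle vary with the scale (Section \ref{sec:open}). This can be done in either direction, with an arbitrarily small loss of volume density. The essential point is that the resulting bubbles approach the edge model at a polynomial rate $R^{-\nu}$.

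Third, a bubble of size $r^{1+\eta}$ can be glued into a ball of radius $r$ centered on the edge (Section \ref{sec:insert}). The error is of order $r^{\eta\nu-2}$, which is much smaller than $r^{\alpha-2}$ if $\alpha<\eta\nu$.

For Theorem \ref{thm:realize}, each bubble contains a long annulus of a prescribed cone and, further inside, a new edge on which we repeat the construction. Letting $\eta\to0$ gives a Cantor set of dimension $n-2$ (Section \ref{sec:realize}). Theorem \ref{thm:NH} then follows from an explicit degeneration of metrics on $S^{n-1}$ (Section \ref{sec:path}). For Theorems \ref{thm:top} and \ref{thm:4d}, the bubbles carry topology, and we place them in the gaps of a nowhere dense set of positive area (Section \ref{sec:top}).

\subsection{Related literature}

The closest work to Theorem \ref{thm:realize} is due to Hu, Huang and Liu \cite{HHL1,HHL2}. They construct limits in which tangent cones with different Euclidean factors occur at every point of a set of dimension $n-2$. This disproves \cite[Conjecture 1.1]{CN} and \cite[Conjecture 2.16]{Naber}. The latter conjecture had been proposed in \cite{BPS} as a route to \cite[Conjecture 1.2]{CN}. The two cones in the main theorems of \cite{HHL1,HHL2} are both homeomorphic to $\R^n$, so those theorems do not decide the conjectures considered here.

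Several features of our construction are already present in their work. These are the recursive scheme with summable changes of density, cross-sections with varying angle and fixed volume, and conformal corrections near the axis. Our local estimates are different, and we do not use their results.

The idea of inserting topology along a singular curve is due to Perelman \cite{Perelman}. Menguy \cite{Menguy} used it to produce a four-dimensional limit with infinite topology near a point. Further examples of non-homeomorphic tangent cones at a single point are due to Reiser \cite{Reiser}. In the collapsed setting, Hupp, Naber and Wang \cite{HNW} built limits with no manifold points. They also use singular warping factors to create large Ricci curvature.

Section \ref{sec:path} relies on Cheeger deformations \cite{Cheeger}, in the spirit of \cite{GZ}. Degenerations to suspensions with positive Ricci curvature go back to Anderson \cite{Anderson} and Otsu \cite{Otsu}. Zhou \cite{Zhou} showed that a cone over $S^3/Q_8$ can be smoothed within $\R^4$, and the same topological phenomenon underlies our case $n=5$.

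\subsection{Open questions}

Our bubbles with nontrivial topology require a small angle. Some restriction is necessary, by the Reifenberg theorem of \cite{CC}.

\begin{question}
For which $\beta$ can $\R^{n-2}\times C(S^1_\beta)$ be the tangent cone at a non-manifold point?
\end{question}

\begin{question}
Which groups $\Gamma$ can occur as $\Gamma_x$ at infinitely many points of a compact four-dimensional limit?
\end{question}

\section{Preliminaries}

Throughout, $n\ge3$. The letters $c$ and $C$ denote positive constants that may change from line to line. When a symmetric matrix is compared with a scalar, the scalar stands for a multiple of the identity. We write $C(h)$ for the cone over a metric $h$. We often use the formula
\begin{equation}\label{eq:conf}
\Ric_{e^{2u}g}=\Ric_g-(n-2)(\Hess u-du\otimes du)-\big(\Delta u+(n-2)|du|^2\big)g\,.
\end{equation}

The following lemma is a version of \cite[Lemma 2.1]{CN}. We include its short proof.

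\begin{lemma}[Necks]\label{lem:neck}
Let $(h_\xi)_{\xi\in[0,1]}$ be a smooth path of metrics on a closed connected $(n-1)$-manifold $Z$, with constant volume and $\Ric\ge n-2$. Let $0<\kappa_1<\kappa_0\le1$. Then $\R\times Z$ has a metric with $\Ric\ge0$ such that one end is a punctured neighbourhood of the tip of $C(\kappa_0^2h_0)$, and the other is the complement of a bounded set in $C(\kappa_1^2h_1)$.
\end{lemma}

\begin{proof}
By Moser's theorem \cite{Moser}, after an isotopy we may assume that the volume form of $h_\xi$ is independent of $\xi$. Let $\xi(\sigma)\in[0,1]$ be smooth, equal to $0$ for $\sigma\le0$ and to $1$ for $\sigma\ge1$. Let $\kappa(\sigma)$ be smooth and nonincreasing, equal to $\kappa_0$ for $\sigma\le-1$ and to $\kappa_1$ for $\sigma\ge2$, with $\kappa'<0$ on $[0,1]$. Consider
\[
e^{2U(s)}\big(ds^2+h_{\xi(\eps s)}\big)\,,\qquad U'(s)=\kappa(\eps s)\,.
\]
We compute its Ricci tensor in a frame that is orthonormal for the metric in brackets. Since $\partial_sh$ is traceless, the radial entry is $-(n-1)\eps\kappa'+O(\eps^2)$. The mixed entries are $O(\eps)$. The tangential block is at least $(n-2)(1-\kappa^2)-\eps\kappa'+O(\eps)$. The error terms vanish unless $\eps s\in[0,1]$, and there $-\kappa'$ and $1-\kappa^2$ are bounded below by positive constants. Hence $\Ric\ge0$ for small $\eps$. Finally, $e^{2\kappa s}(ds^2+h)$ is the cone $C(\kappa^2h)$ when $\kappa$ and $h$ are constant.
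\end{proof}

Cones are scale invariant. Thus a space with a conical end can be cut at any large radius and continued by a rescaled neck.

In Section \ref{sec:top} we also need Perelman's gluing theorem \cite[Section 4]{Perelman}; see \cite{BWW} for a detailed proof. Second fundamental forms are taken with the sign that makes them positive for Euclidean balls.

\begin{theorem}\label{thm:glue}
Let two Riemannian manifolds have isometric compact boundaries, and $\Ric>0$ near these boundaries. Suppose that the sum of the two second fundamental forms is positive definite. Then the glued metric can be changed in an arbitrarily small neighbourhood of the common boundary so that it is smooth and has $\Ric>0$ there.
\end{theorem}

\section{Metrics with edges}\label{sec:edges}

\subsection{The Ricci tensor}

Write $z=(x,y)\in\R^{n-2}\times\R^2$. Let $(\rho,\theta)$ be polar coordinates for $y$, and let $\Sigma:=\{\rho=0\}$. All sets and functions in $\R^n$ that we consider are invariant under rotations of $y$. Derivatives $D$ and Laplacians $\Delta$ are taken in the variables $(x,\rho)$, whereas smoothness refers to $\R^n$. To a pair of functions $f=(u,w)$ we associate the metric
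\[
g_f:=e^{2u}\big(dx^2+d\rho^2+e^{2w}\rho^2d\theta^2\big)\,.
\]
It has cone angle $2\pi e^{w}$ along $\Sigma$. It is smooth if $f$ is smooth and $w=0$ on $\Sigma$.

Let $\Rc(f)$ be the matrix of $\Ric_{g_f}$ in the frame $\partial_{x_i},\partial_\rho,(\rho e^w)^{-1}\partial_\theta$, off $\Sigma$. Put $F=\rho e^w$. The Ricci tensor of $dx^2+d\rho^2+F^2d\theta^2$ is $(-D^2F/F)\oplus(-\Delta F/F)$. By \eqref{eq:conf}, it follows that
\[
\Rc(f)=Lf+Q(Df)\,,
\]
where both terms are block diagonal. The $(x,\rho)$-block and the angular entry of $Lf$ are
\begin{gather*}
-D^2w-\frac{D\rho\otimes Dw+Dw\otimes D\rho}{\rho}-(n-2)D^2u-\Big(\Delta u+\frac{u_\rho}\rho\Big)I\,,\\
-\Delta w-\frac{2w_\rho}\rho-\Delta u-(n-1)\frac{u_\rho}\rho\,.
\end{gather*}
Those of $Q(Df)$ are
\begin{gather*}
-Dw\otimes Dw+(n-2)Du\otimes Du-\big(Du\cdot Dw+(n-2)|Du|^2\big)I\,,\\
-|Dw|^2-(n-1)Du\cdot Dw-(n-2)|Du|^2\,.
\end{gather*}
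In particular, adding a constant pair to $f$ does not change $\Rc(f)$. Moreover $|Lf|\le C(|D^2f|+|Df|/\rho)$, and $Lf$ is locally bounded if $f$ is smooth and $w$ is constant on $\Sigma$. For a pair $v$ and a function $\chi$ we have
\begin{align}
\Rc(f+v)&=\Rc(f)+Lv+O\big(|Dv|(|Df|+|Dv|)\big)\,,\label{eq:sum}\\
L(\chi v)&=\chi Lv+O\big(|D^2\chi||v|+|D\chi|(|Dv|+|v|/\rho)\big)\,.\label{eq:product}
\end{align}

\subsection{Gaining curvature near the edge}

For $\alpha\in(0,1)$ and $\tau\in[0,1]$, set
\[
\rho_\tau:=\sqrt{\rho^2+\tau^2}\,,\qquad V_{\alpha,\tau}:=-(\rho_\tau^\alpha-\tau^\alpha)\,(1,n)\,.
\]
This pair vanishes on $\Sigma$ and is smooth if $\tau>0$. We claim that
\begin{equation}\label{eq:V}
LV_{\alpha,\tau}\ge\alpha^2\rho_\tau^{\alpha-2}\,,\qquad |DV_{\alpha,\tau}|+|V_{\alpha,\tau}|/\rho\le C\rho_\tau^{\alpha-1}\,.
\end{equation}
The second bound is elementary. For the first, let $p=\rho_\tau^\alpha$. The matrix $LV_{\alpha,\tau}$ is diagonal, and its entries in the directions $x$, $\rho$, $\theta$ are
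\[
p''+\frac{p'}\rho\,,\qquad (2n-1)p''+(2n+1)\frac{p'}\rho\,,\qquad (n+1)p''+(3n-1)\frac{p'}\rho\,.
\]
The claim follows because $p'/\rho=\alpha\rho_\tau^{\alpha-2}$ and $p''\ge(\alpha-1)p'/\rho$.

\begin{lemma}\label{lem:gain}
Fix $\alpha\in(0,1)$, $\gamma\in(0,1]$, $A>0$ and $\chi\in C^\infty_c(\R^n)$. There is $C$ such that, for all $\delta,\tau\in[0,1]$,
\[
\Rc(f+\delta\chi^2V_{\alpha,\tau})\ge\Rc(f)+\delta\Big(\frac{\alpha^2}2\chi^2\rho_\tau^{\alpha-2}-C\Big)
\]
at every point off $\Sigma$ where $|Df|\le A\rho_\tau^{\gamma-1}$.
\end{lemma}

\begin{proof}
We may assume that $\gamma\le\alpha$. By \eqref{eq:V}, $|D(\chi^2V_{\alpha,\tau})|\le C(\chi^2\rho_\tau^{\alpha-1}+|\chi|\rho_\tau^\alpha)$. Hence \eqref{eq:sum}--\eqref{eq:V} show that $\Rc$ increases by at least
\[
\delta\alpha^2\chi^2\rho_\tau^{\alpha-2}-C\delta\big(1+|\chi|\rho_\tau^{\alpha-1}+\chi^2\rho_\tau^{\alpha+\gamma-2}\big)\,.
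\]
By Young's inequality, the last two terms are bounded by half of the first term plus $C\delta$.
\end{proof}

\subsection{Admissible spaces and their smoothing}

\begin{definition}
A continuous pair $f=(u,w)$ on an open set $\Omega\subset\R^n$ is an \emph{edge pair} if:
\begin{itemize}
\item[(i)] $f$ is smooth off $\Sigma$, the restriction $f_0=(u_0,w_0):=f|_\Sigma$ is smooth, and $w_0\le0$;
\item[(ii)] near each point of $\Omega\cap\Sigma$ there are $\gamma\in(0,1]$ and $C$ such that $|D^j(f-f_0)|\le C\rho^{\gamma-j}$ for $j=0,1,2$. Here $f_0$ is viewed as a function of $x$.
\end{itemize}
\end{definition}

\begin{definition}
An \emph{admissible space} is a connected $n$-manifold $M$ with a compact set $K$ and a smooth metric $g$ on $M\setminus K$ such that $\Ric\ge0$ and the following holds. The set $K$ is covered by finitely many disjoint charts $\Omega\subset\R^n$. In each of them:
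\begin{itemize}
\item[(i)] $K\cap\Omega\subset\Sigma$, and $g=g_f$ for an edge pair $f$;
\item[(ii)] $f$ is smooth off $K$, and $w=0$ on $\Sigma\setminus K$;
\item[(iii)] $\Ric>0$ on $\Omega\setminus K$.
\end{itemize}
A \emph{patch of angle} $\beta\in(0,1)$ is an open subset of the charts on which $f=(u,\log\beta)$, where $u$ is smooth and $e^{2u}|dz|^2$ has positive Ricci curvature. Patches may be disconnected.
\end{definition}

Distances are measured along curves in $M\setminus K$ and extended to $M$ by continuity. This makes sense because $g_f$ is locally biLipschitz to the Euclidean metric and $\Sigma$ has codimension two. Since $f$ is continuous, the tangent cone at a point of $\Sigma$ is $\R^{n-2}\times C(S^1_{e^{w}})$.

\begin{proposition}[Smoothing]\label{prop:smooth}
Let $(M,g)$ be a closed admissible space. There are smooth metrics on $M$ with $\Ric\ge0$, equal to $g$ outside the charts, whose distances converge uniformly and whose volumes converge to those of $g$.
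\end{proposition}

\begin{proof}
We work in one chart. Choose cutoffs $\chi_1$ and $\chi$ supported in a thin neighbourhood of $K$, with $\chi_1=1$ near $K$ and $\chi=1$ near $\supp\chi_1$. Let $\gamma$ be an exponent for $f$ on $\supp\chi$, and put $\alpha=\gamma/2$. Let $\varphi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small positive $\kappa,\delta,\tau$, chosen in this order, set $\zeta:=(\tau/\rho_\tau)^\kappa$ and
\[
\tilde f:=f-\chi_1\varphi(\rho/\tau)(f-f_0)-(0,\chi_1w_0\zeta)+\delta\chi^2V_{\alpha,\tau}\,.
\]
This pair is smooth. Since $w_0$ is supported in $K$, its second component vanishes on $\Sigma$. Hence $g_{\tilde f}$ is smooth. We check that $\Rc(\tilde f)>0$ on $\supp\chi$.

\smallskip
\emph{Step 1: points of $\supp\chi_1$ close to $\Sigma$.} Here $\chi_1w_0=w_0$, so
\[
\tilde f=(u_0,\omega)+e+\delta V_{\alpha,\tau}\,,\qquad\omega:=w_0(1-\zeta)\,,\qquad e:=(1-\chi_1\varphi(\rho/\tau))(f-f_0)\,.
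\]
We have $|De|\le C\rho_\tau^{\gamma-1}$ and $|Le|\le C\rho_\tau^{\gamma-2}$. For $\rho\ge\tau$ this follows from the definition of an edge pair. For $\rho\le\tau$ it holds because $e=(1-\chi_1)(f-f_0)$ is a fixed smooth pair vanishing on $\Sigma$.

Next, $|D(u_0,\omega)|\le C(1+\kappa/\rho_\tau)$ and $(1-\zeta)/\rho\le C/\rho_\tau$. Therefore all terms of $\Rc(u_0,\omega)$ are $O(1/\rho_\tau)$, with one exception. With $q=\rho^2/\rho_\tau^2$, the $\rho\rho$ entry and the angular entry contain
\[
-\omega_{\rho\rho}-\frac{2\omega_\rho}\rho-\omega_\rho^2=\frac{\kappa|w_0|\zeta}{\rho_\tau^2}\big(3-(2+\kappa)q-\kappa|w_0|\zeta q\big)\,.
\]
This is nonnegative if $\kappa(1+\max|w_0|)\le1$. By \eqref{eq:sum} and \eqref{eq:V},
\[
\Rc(\tilde f)\ge\delta(\alpha^2-C\kappa)\rho_\tau^{\alpha-2}-C\rho_\tau^{\gamma-2}\,,
\]
with $C$ independent of $\kappa$, $\delta$ and $\tau$. Fix $\kappa$ so that $C\kappa\le\alpha^2/2$. Since $\alpha<\gamma$, there is $\rho_1=\rho_1(\delta)>0$ such that $\Rc(\tilde f)>0$ at these points whenever $\rho,\tau\le\rho_1$.

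\smallskip
\emph{Step 2: points of $\supp\chi\setminus\supp\chi_1$.} These stay away from $K$, so $Df$ is bounded and $\Rc(f)\ge c$. Here $\tilde f=f+\delta\chi^2V_{\alpha,\tau}$. By Lemma \ref{lem:gain}, $\Rc(\tilde f)>0$ if $\delta$ is small, uniformly in $\tau$.

\smallskip
\emph{Step 3: points with $\rho\ge\rho_1$.} On this set $\tilde f\to f+\delta\chi^2V_{\alpha,0}$ in $C^2$ as $\tau\to0$. Apply Lemma \ref{lem:gain} with $\tau=0$. The term in brackets is positive in a neighbourhood of $K$ that does not depend on $\delta$. On the rest of $\supp\chi$ we have $\Rc(f)\ge c$. So the limit has positive Ricci curvature for small $\delta$, and $\Rc(\tilde f)>0$ here for small $\tau$.

\smallskip
Now let $\delta\to0$, with $\tau$ sufficiently small in terms of $\delta$. Then $g_{\tilde f}\to g$ locally uniformly off $\Sigma$. Since $w_0\le0$, we also have $(1-o(1))g\le g_{\tilde f}\le Cg$. All the distances involved can be computed with curves that avoid $\Sigma$. The convergence of distances and volumes follows.
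\end{proof}

\section{Opening and closing an edge}\label{sec:open}

From now on we write $R=|z|$, $s=\log R$ and $t=\rho/R\in[0,1]$.

\begin{definition}
A \emph{$\beta$-bubble} is a complete space $N$ which is admissible, except that $K$ is unbounded in one chart. This chart is $\{R>1\}$, and its complement in $N$ is compact. In it $f=(0,\log\beta)+v$, where, for some $\nu\in(0,1)$ and all large $R$,
\begin{equation}\label{eq:bubble}
|v|\le CR^{-\nu}\,,\qquad|Dv|\le CR^{-\nu-1}t^{-1/2}\,,\qquad Lv\ge cR^{-\nu-2}t^{-3/2}\,.
\end{equation}
We denote by $N_{R_0}$ the compact region of $N$ bounded by $\{R=R_0\}$.
\end{definition}

The cones $C(S^{n-1}_\lambda)$ and $\R^{n-2}\times C(S^1_\beta)$ have volume densities $\lambda^{n-1}$ and $\beta$. The next proposition connects them whenever the density strictly decreases outwards.

\begin{proposition}\label{prop:open}
Let $\lambda,\beta\in(0,1)$.
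\begin{itemize}
\item[(i)] Suppose that $\beta<\lambda^{n-1}$. There is a metric $g_f$ on $\R^n\setminus\{0\}$ which is a punctured neighbourhood of the tip of $C(S^{n-1}_\lambda)$ on $\{R\le1\}$, and the end of a $\beta$-bubble on $\{R>1\}$.
\item[(ii)] Suppose that $\lambda^{n-1}<\beta$. There is an admissible metric $g_f$ on $\R^n$ which has a patch of angle $\beta$ around the origin, and is the complement of a bounded set in $C(S^{n-1}_\lambda)$ on $\{R\ge1\}$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: profiles.} We choose smooth functions $\Theta<\mathcal W\le0$ and $B\ge0$ of $\sigma\in\R$. The first two will be the logarithms of the density and of the angle. Let $J:=\supp B$.

In case (i) we require that:
\begin{itemize}
\item $\Theta=(n-1)\log\lambda$ for $\sigma\le0$, and $\Theta'<0$ for $\sigma>0$;
\item $\mathcal W=0$ for $\sigma\le2$, and $\{B>0\}=(1,\infty)$;
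\item $\Theta=\log\beta+e^{-\sigma}$, $\mathcal W=\log\beta+2e^{-\sigma}$ and $B=e^{-\sigma/2}$ for large $\sigma$.
\end{itemize}
In case (ii) we require that:
\begin{itemize}
\item $\Theta=(n-1)\log\lambda$ for $\sigma\ge0$, $\Theta'<0$ for $\sigma<0$, and $\Theta<\log\beta\le\mathcal W$;
\item $\mathcal W=\log\beta$ for $\sigma\le-3$, and $\mathcal W=0$ for $\sigma\ge-2$;
\item $\{B>0\}=(-4,-1)$.
\end{itemize}
Such functions exist by the assumptions on $\lambda$ and $\beta$. Set
\[
\Lambda:=e^{(\Theta-\mathcal W)/(n-1)}\in(0,1)\,,\qquad H:=-\Lambda\Theta'=-(n-1)\Lambda'-\Lambda\mathcal W'\,.
\]
Then $H>0$ on $J$ and $B>0$ on $\supp\mathcal W'$. By compactness and the explicit formulas for large $\sigma$,
\begin{equation}\label{eq:profile}
\begin{gathered}
|\Lambda'|+|\mathcal W'|+|\mathcal W''|+B^2+B'^2+B''^2\le CH\,,\qquad H\le C(1-\Lambda)\qquad\text{on }J\,,\\
H\le CB^2\qquad\text{on }\supp\mathcal W'\,.
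\end{gathered}
\end{equation}
For small positive $c_1$ and $\eps$, chosen in this order, define
\[
U'(s)=\Lambda(\eps s)\,,\qquad W(s)=\mathcal W(\eps s)\,,\qquad b(s)=\sqrt{c_1\eps}\,B(\eps s)\,,
\]
and
\[
f:=f^0+f^1\,,\qquad f^0:=(U(s)-s,\,W(s))\,,\qquad f^1:=b(s)^2R^{-1/2}\,V_{1/2,0}\,.
\]
Below, the profiles are evaluated at $\sigma=\eps s$.

\smallskip
\emph{Step 2: the radial part.} We have
\[
g_{f^0}=e^{2U}\big(ds^2+g_{S^{n-2}_+}+e^{2W}t^2d\theta^2\big)\,,
\]
where $t$ is the height function on the unit hemisphere $S^{n-2}_+$. Using $\Hess t=-t\,g_{S^{n-2}_+}$ and \eqref{eq:conf}, we find that $R^2\Rc(f^0)$ has the following entries:
\begin{align*}
\text{radial:}\quad&\eps H-W''-W'^2\,,\\
\text{along }S^{n-2}_+\text{:}\quad&(n-2)(1-U'^2)-U''-U'W'\,,\\
\text{angular:}\quad&(n-2)(1-U'^2)-U''-(n-1)U'W'-W''-W'^2\,.
\end{align*}
The only off-diagonal term is $-W'\nabla t/t$, which pairs the radial direction with $S^{n-2}_+$.

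Outside $J$ we have $f=f^0$, $W'=0$ and $-(n-1)U''=\eps H$. So $\Rc(f)\ge0$ there, with strict inequality where $\Theta'<0$.

\smallskip
\emph{Step 3: the correction.} On $J$ we have $R|Df^0|\le C$ and $R|Df^1|\le C(b^2+|bb'|)t^{-1/2}$. By \eqref{eq:sum}--\eqref{eq:V},
\[
R^2\big(\Rc(f)-\Rc(f^0)\big)\ge\tfrac14b^2t^{-3/2}-C\big((b^2+|bb'|)t^{-1/2}+b^4t^{-1}+b'^2+|bb''|\big)\,.
\]
Since $b$ is small, Young's inequality bounds the right-hand side from below by
\[
\tfrac18b^2t^{-3/2}-C(b^2+b'^2+b''^2)\,.
\]
By \eqref{eq:profile}, we can fix $c_1$ so that the last term is at most $\eps H/4$ in absolute value.

\smallskip
\emph{Step 4: positivity on $J$.} Let $\eps$ be small. By \eqref{eq:profile}, $|W''|+W'^2\le C\eps^2H$ and $|U''|+|W'|\le C\eps(1-\Lambda)$. Hence $R^2\Rc(f)$ is bounded below by a matrix with an off-diagonal term of norm at most $\eps|\mathcal W'|/t$ and with diagonal entries
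\[
P_1=\tfrac12\eps H+\tfrac18b^2t^{-3/2}\quad\text{(radial)}\,,\qquad P_2=\tfrac12(1-\Lambda)+\tfrac18b^2t^{-3/2}\quad\text{(all others)}\,.
\]
We have $P_2\ge c(1-\Lambda)^{2/3}(b^2t^{-3/2})^{1/3}$. On $\supp\mathcal W'$, this and \eqref{eq:profile} give
\[
P_1P_2\ge c\,b^{8/3}(1-\Lambda)^{2/3}t^{-2}\ge c\,\eps^{4/3}H^2t^{-2}\,,\qquad(\eps\mathcal W'/t)^2\le C\eps^2H^2t^{-2}\,.
\]
For small $\eps$, the square of the off-diagonal term is therefore at most $P_1P_2/4$. We conclude that
\begin{equation}\label{eq:lower}
R^2\Rc(f)\ge\tfrac12\min(P_1,P_2)>\tfrac1{16}b^2t^{-3/2}\qquad\text{on }J\,.
\end{equation}

\smallskip
\emph{Step 5: conclusion.} Away from the origin, $f$ is an edge pair with exponent $1/2$. Where $\Theta$ is constant, $g_f$ is the cone $C(S^{n-1}_\lambda)$.

In case (i) take $K=\Sigma\cap\{\eps s\ge1\}$. Since $U'-1=O(e^{-\eps s})$, we can normalize $U$ so that $U-s\to0$ at infinity. The first two bounds in \eqref{eq:bubble} then hold with $\nu=\eps$. The third follows from \eqref{eq:lower}, because $b^2=c_1\eps R^{-\eps}$ and $|Q(Dv)|\le CR^{-2\eps-2}t^{-1}$ for large $R$.

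In case (ii) take $K=\Sigma\cap\{R\le e^{-1/\eps}\}$, with chart $\{R<1\}$. For $\eps s\le-5$, we replace $U'$ by a smooth continuation with $U''<0$ which equals $1-e^{2s}$ for very negative $s$. By Step 2, the Ricci curvature stays positive. Near the origin we now have $f=(\mathrm{const}-R^2/2,\log\beta)$, which gives a patch.
\end{proof}

\begin{remark}\label{rem:start}
For every $\beta\in(0,1)$, the sphere $S^n$ carries an admissible metric with a patch of angle $\beta$. Indeed, the end in (ii) is $dr^2+(\lambda r)^2g_{S^{n-1}}$. For large $r$ we replace $\lambda r$ by a concave function that closes the metric smoothly, with final slope $-1$.
\end{remark}

\section{Inserting bubbles along an edge}\label{sec:insert}

\begin{proposition}\label{prop:insert}
Let $(M,g)$ be a closed admissible space with distance $\dist$. Let $P$ be a patch of angle $\beta$, on which $f=(u,\log\beta)$, and let $K_0\subset P\cap\Sigma$ be compact. Let $N$ be a $\beta$-bubble and let $\eta,\eps\in(0,1)$.

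There is an admissible metric $g^\sharp$, equal to $g$ outside $P$ and given on $P$ by an edge pair that agrees with $f$ on $\Sigma$, with the following property. For every large $R_0$ there are $r_0\in(0,1)$ and $C$ such that the following holds. Let $B_i=B_{r_i}(x_i)$ be finitely many disjoint Euclidean balls with $x_i\in K_0$ and $r_i\le r_0$, and put $\ell_i:=r_i^{1+\eta}$. Then each $B_i\subset(M,g^\sharp)$ can be replaced, independently of the others, by a region $B_i'$ so that:
\begin{itemize}
\item[(i)] The resulting space $(M',\dist')$ is closed and admissible.
\item[(ii)] The region $B_i'$ is the union of $B_i\setminus B_{R_0\ell_i}(x_i)$, with a new metric, and a \emph{core}. The core is a copy of $N_{R_0}$ with distances multiplied by $\ell_ie^{u(x_i)}$. Both $B_i$ and $B_i'$ have intrinsic diameter at most $Cr_i$.
\item[(iii)] Let $\pi:M'\to M$ send the $i$-th core to $x_i$ and be the identity elsewhere. Let $r(p):=r_i$ for $p\in B_i'$, and $r(p):=0$ outside these regions. Then
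\[
|\dist'(p,q)-\dist(\pi p,\pi q)|\le\eps\big(\dist(\pi p,\pi q)+r(p)+r(q)\big)\qquad\text{for all }p,q\in M'\,.
\]
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the metric $g^\sharp$.} Let $\nu$ be the exponent of $N$, and fix $0<\alpha<\eta\nu$. Let $\chi\in C_c^\infty(P)$ be equal to $1$ near $K_0$. Define $g^\sharp$ by the pair $f^\sharp:=f+\delta\chi^2V_{\alpha,0}$. On $\supp\chi$ we have $\Rc(f)\ge c$. By Lemma \ref{lem:gain}, $g^\sharp$ is admissible for small $\delta$. We fix such a $\delta$, small also in terms of $\eps$.

\smallskip
\emph{Step 2: gluing in one ball.} Translate $x_i$ to the origin and drop the index $i$. Let $\bar v:=f^\sharp-f^\sharp(0)$. For small $r_0$, \eqref{eq:V} and the smoothness of $u$ give, on $B_r$,
\[
|\bar v|\le CR^\alpha\,,\qquad|D\bar v|\le C\rho^{\alpha-1}\,,\qquad L\bar v\ge c\rho^{\alpha-2}\,.
\]
Let $v$ be as in \eqref{eq:bubble}, and put $v_\ell(z):=v(z/\ell)$ and $\mu:=(\ell/R)^\nu$. For $R\ge R_0\ell$ we have
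\[
|v_\ell|\le C\mu\,,\qquad|Dv_\ell|\le C\mu R^{-1}t^{-1/2}\,,\qquad Lv_\ell\ge c\mu R^{-2}t^{-3/2}\,.
\]
All these constants are independent of $R_0$, $r$ and the center.

Choose radial cutoffs $\chi_0,\chi_1$ with $|D^j\chi_0|+|D^j\chi_1|\le CR^{-j}$ for $j\le2$, as follows. The function $\chi_1$ is $0$ for $R\le R_0\ell$ and $1$ for $R\ge2R_0\ell$. The function $\chi_0$ is $1$ for $R\le r/2$ and $0$ for $R\ge3r/4$. We take $r_0$ so small that $2R_0\ell<r/2$, and we set
\[
f':=f^\sharp(0)+\chi_1\bar v+\chi_0v_\ell\,.
\]
Near $R=r$ this equals $f^\sharp$. For $\ell<R\le R_0\ell$ it equals $(u(0),\log\beta)+v_\ell$, which describes the end of $N$ scaled by $\ell e^{u(0)}$. We can therefore fill in the core.

The pair $f'$ is an edge pair. Indeed, on $\Sigma$ its second component is a convex combination of $\log\beta$ and the second component of the pair of $N$, so it is nonpositive.

It remains to check that $\Rc(f')>0$ for $R_0\ell\le R\le r$. We use \eqref{eq:product} for the linear part. The quadratic part is at most $C|D(\chi_1\bar v)|^2+C|D(\chi_0v_\ell)|^2$. We obtain
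\begin{align*}
R^2\Rc(f')\ge{}&\chi_1(c-C\rho^\alpha)R^\alpha t^{\alpha-2}+\chi_0(c-C\mu)\mu t^{-3/2}\\
&-C\big(R^\alpha\mathbf 1_{\{R\le2R_0\ell\}}+\mu\mathbf 1_{\{R\ge r/2\}}\big)t^{-1}\,.
\end{align*}
If $R_0$ is large and $r_0$ is small, the first two brackets are at least $c/2$.

Where $R\le2R_0\ell$, we have $\chi_0=1$ and $\mu\ge(2R_0)^{-\nu}$, while $R^\alpha\to0$ as $r_0\to0$. So the second term absorbs the error. Where $R\ge r/2$, we have $\chi_1=1$ and $\mu\le2r^{\eta\nu}=o(R^\alpha)$. So the first term absorbs the error. Elsewhere there is no error term. This proves (i) and (ii).

\smallskip
\emph{Step 3: distances.} Outside the cores, $|f'-f|\le C(\delta+R_0^{-\nu}+r_0^\alpha)$, where the coefficient of $\delta$ does not depend on $\delta$. Hence we may assume that lengths there agree up to a factor $1+\eps_1$, with $\eps_1\ll\eps$.

Call $B_{R_0\ell_i}(x_i)$ the $i$-th core of $M$. In both spaces the $i$-th core has intrinsic diameter at most $C\ell_i$, where $C$ now depends on $R_0$. Moreover, every curve from this core to $\partial B_i$ has length at least $cr_i$.

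Take a curve of length $l$ joining $p$ to $q$ in $M'$, or $\pi p$ to $\pi q$ in $M$. Follow it, and whenever it enters a core, replace the arc up to the last exit from that core by a short arc in the corresponding core of the other space. Each core is used at most once. If the $i$-th core is used, then the curve spends length at least $cr_i$ in the $i$-th region, unless that region contains both endpoints. So the radii $r_i$ of the cores used add up to at most $l/c+r(p)+r(q)$. The new curve has length at most
\[
(1+\eps_1)l+Cr_0^\eta\big(l/c+r(p)+r(q)\big)\,.
\]
Applying this in both directions gives (iii) for small $r_0$.
\end{proof}

\section{Prescribed tangent cones: proof of Theorem \ref{thm:realize}}\label{sec:realize}

\subsection{The bubbles}

Fix $0<\beta_1<\beta_2<\cdots$ converging to $\lambda^{n-1}$, and a sequence $\xi_k$ that is dense in $[0,1)$. For each $k$ choose $\kappa_k''<\kappa_k<\kappa_k'$ with
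\[
\beta_k<(\kappa_k''\lambda)^{n-1}\,,\qquad(\kappa_k'\lambda)^{n-1}<\beta_{k+1}\,.
\]
Note that $\kappa_k\to1$. We build a $\beta_k$-bubble $N_k$ from the inside out.

Start with the space of Proposition \ref{prop:open}(ii) that has a patch $P_{k+1}$ of angle $\beta_{k+1}$ and the end $C(S^{n-1}_{\kappa_k'\lambda})$. Fix a closed $(n-2)$-dimensional cube $I_{k+1}\subset P_{k+1}\cap\Sigma$.

Next attach a neck from Lemma \ref{lem:neck} leading to $C(\kappa_k^2h_{\xi_k})$. This cone is the blow-down of the resulting space. Hence there is a radius $\varrho_k$ such that, for every $p\in I_{k+1}$,
\begin{equation}\label{eq:plateau}
\varrho_k^{-1}B_{k\varrho_k}(p)\ \text{ is $\tfrac1k$-close to the ball of radius $k$ about the tip of }C(\kappa_k^2h_{\xi_k})\,,
\end{equation}
in the pointed Gromov--Hausdorff sense.

Outside all the balls $B_{3k\varrho_k}(p)$, attach a second neck that runs back along the same path to $C(S^{n-1}_{\kappa_k''\lambda})$. Finally, attach the end given by Proposition \ref{prop:open}(i) with angle $\beta_k$. The regions $(N_k)_{R_0}$ are standard balls, so inserting $N_k$ does not change the diffeomorphism type.

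Let $X_1$ be the sphere of Remark \ref{rem:start}, with a patch $P_1$ of angle $\beta_1$ and a cube $I_1\subset P_1\cap\Sigma$. All these models are now fixed. Below, $A_k$ and $A_k'$ denote nondecreasing sequences of constants $\ge1$ that depend only on the models. In particular, they do not depend on the parameters $\eps_j,r_j$ chosen next.

\subsection{The iteration}

Suppose that $X_k$ is an admissible sphere containing $m_k$ disjoint scaled copies of $P_k$. Apply Proposition \ref{prop:insert} to the union of these patches and of their cubes, with
\[
N=N_k\,,\qquad\eta=1/k\,,\qquad\eps=\eps_k\,.
\]
Take $R_0$ so large that the core contains the balls $B_{3k\varrho_k}(p)$ above. In each patch, use the balls of radius $r_k$ centered at the points of the grid $G_k:=I_k\cap3r_k\Z^{n-2}$. This produces $X_{k+1}$, with $m_{k+1}=m_k\,\#G_k$ copies of $P_{k+1}$, and a map $\pi_k:X_{k+1}\to X_k$.

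Put
\[
\sigma_k:=\prod_{j<k}r_j^{1+1/j}\,,\qquad\delta_k:=\sigma_kr_k/A_k\,.
\]
By Proposition \ref{prop:insert}(ii), the copies of $P_k$ in $X_k$ are scaled by factors comparable to $\sigma_k$, with constants depending only on the models. Hence, for a suitable $A_k$ and all $x,x'$ in one copy of $I_k$,
\begin{equation}\label{eq:cube}
\dist_{X_k}(x,x')\ge\sigma_k|x-x'|/A_k\,.
\end{equation}
Also $\#G_k\ge r_k^{-(n-2)}/A_k$ when $r_k$ is small.

Let $e_k:=\eps_k(\diam X_k+2)$. By Proposition \ref{prop:insert}(iii), $\pi_k$ has distortion at most $e_k$. Its image is $e_k$-dense if $r_k$ is small. We choose $\eps_k$ so small that $\eps_k(1+A_k/\sigma_k)\le1/2$ and, for $k\ge2$,
\begin{equation}\label{eq:ek}
e_k\le e_{k-1}/2\,,\qquad e_k\le\delta_{k-1}/8\,,\qquad e_k\le F\varrho_{k-1}/k\,.
\end{equation}
The last inequality is required for each of the finitely many factors $F$ by which a copy of $N_{k-1}$ in $X_k$ is scaled. We then choose $r_k$ small. One further smallness condition on $r_k$ is imposed in Section \ref{subsec:dim}.

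We can realize all the $X_k$ in one complete metric space so that $\dist(p,\pi_kp)\le e_k$ for $p\in X_{k+1}$. They converge to a compact space $X$, whose Hausdorff distance from $X_k$ is at most $4e_k$. Their diameters are bounded, and they all contain the same rotationally symmetric cap of $X_1$. By Proposition \ref{prop:smooth} and a diagonal argument, $X$ is a limit without collapse of smooth metrics on $S^n$ with $\Ric\ge0$.

A sequence $\omega\in\prod_kG_k$ selects points $y_k(\omega)\in X_k$, as follows. The point $y_1$ is $\omega_1$. The point $y_{k+1}$ is the grid point $\omega_{k+1}$ in the core inserted at $y_k$. Since $\pi_ky_{k+1}=y_k$, these points converge to some $y(\omega)\in X$, and $\dist(y(\omega),y_k(\omega))\le2e_k$. The map $y$ is continuous. We let $E$ be its image, which is compact.

\subsection{Tangent cones}

Fix $\omega$. Let $F_k$ be the scaling factor of the core that contains $y_{k+1}(\omega)$. The core contains the ball of radius $3kF_k\varrho_k$ about this point, and the diameters of the spaces are bounded. So $F_k\varrho_k\to0$.

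By \eqref{eq:plateau} and the last condition in \eqref{eq:ek}, the pointed Gromov--Hausdorff distance between $(X,(F_k\varrho_k)^{-1}\dist,y(\omega))$ and $C(\kappa_k^2h_{\xi_k})$ tends to zero. Now $\kappa_k\to1$, and every $Z$ in the closure of the path is a subsequential limit of $(S^{n-1},h_{\xi_k})$. Hence $C(Z)$ is a tangent cone at $y(\omega)$.

In particular $C(S^{n-1}_\lambda)$ is a tangent cone at each point of $E$. So $E\subset\mathcal S^{n-2}$, and $\dim_\haus E\le n-2$.

\subsection{The Hausdorff dimension}\label{subsec:dim}

Suppose that $\omega$ and $\omega'$ first differ at the index $k$. Then $|\omega_k-\omega_k'|\ge3r_k$. By \eqref{eq:cube}, Proposition \ref{prop:insert}(iii) and the choice of $\eps_k$, the distance between $y_{k+1}(\omega)$ and $y_{k+1}(\omega')$ is at least $\sigma_k|\omega_k-\omega'_k|/(2A_k)$. Since $4e_{k+1}\le\delta_k/2$, we get
\begin{equation}\label{eq:sep}
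\dist(y(\omega),y(\omega'))\ge\frac{\sigma_k|\omega_k-\omega_k'|}{3A_k}\ge\delta_k\,.
\end{equation}

Let $\mathfrak m$ be the image under $y$ of the uniform product probability measure on $\prod_kG_k$. Fix $0<d<n-2$, and let $\delta_k\le\varrho<\delta_{k-1}$. By \eqref{eq:sep}, all points of $E\cap B_\varrho(y(\omega))$ have the same first $k-1$ entries. Their $k$-th entries take at most $C(A_k\varrho/(\sigma_kr_k))^{n-2}$ values. Therefore
\begin{align*}
\mathfrak m(B_\varrho(y(\omega)))&\le m_k^{-1}\min\big\{1,\,CA_k^{n-1}(\varrho/\sigma_k)^{n-2}\big\}\le CA_k^{n-1}m_k^{-1}(\varrho/\sigma_k)^d\\
&\le A_k'\,\varrho^d\prod_{j<k}r_j^{\,n-2-(1+1/j)d}\,.
\end{align*}
The constants $A_k'$ do not depend on $d$ or on the radii. So we may require that $r_k\le(A_{k+1}')^{-k}$ for all $k$.

For large $j$, the exponents in the product are at least $(n-2-d)/2$. The factor with $j=k-1$ then absorbs $A_k'$ when $k$ is large. Hence $\mathfrak m(B_\varrho(y(\omega)))\le C(d)\varrho^d$ for all $\omega$ and all small $\varrho$. By the mass distribution principle, $\dim_\haus E\ge d$. Letting $d\uparrow n-2$ completes the proof of Theorem \ref{thm:realize}.\qed

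\section{Degenerating spheres: proof of Theorem \ref{thm:NH}}\label{sec:path}

Let $O:=S^3/Q_8$ if $n=5$, where $Q_8$ is the quaternion group. Let $O:=S^2\times S^{n-4}$ if $n\ge6$.

\begin{proposition}\label{prop:path}
For $n\ge5$ there is a smooth path $(h_\xi)_{\xi\in[0,1)}$ of metrics on $S^{n-1}$ with the following properties. It starts at a round metric, its Ricci curvature and volume are bounded below by positive constants, and as $\xi\to1$ it converges to a space homeomorphic to the suspension of $O$.
\end{proposition}

\begin{proof}
\emph{Step 1: a family of metrics.} We use a cohomogeneity one action of a compact group $G$ with principal orbit $O$. In this section $t\in[0,\pi/k]$ denotes arclength on the orbit space. The round metric is $h=dt^2+\sum_is_i(t)^2\bar h_i$, with the following data.
\begin{itemize}
\item For $n=5$, the group $G=S^3$ acts through $SO(3)$ on the unit sphere of traceless symmetric $3\times3$ matrices. Here $k=3$, the $\bar h_i$ are the squares of the standard left-invariant orthonormal coframe of $S^3$, and
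\[
s_1=4\sin t\,,\qquad s_2=4\sin(\pi/3-t)\,,\qquad s_3=4\sin(\pi/3+t)\,.
\]
\item For $n\ge6$, the group $G=SO(3)\times SO(n-3)$ acts on the unit sphere of $\R^3\times\R^{n-3}$. Here $k=2$, the $\bar h_i$ are the unit round metrics on the two factors of $O$, and $s_1=\sin t$, $s_2=\cos t$.
\end{itemize}
In both cases $\bar h:=\sum_i\bar h_i$ has positive Ricci curvature and is induced by a bi-invariant metric on $G$. Put $\psi:=\sin(kt)/k$. Then $\psi^2$ is a smooth function on $S^{n-1}$, and
\[
s_i\ge\psi\,,\qquad|s_i'|\le4\,,\qquad s_i''=-s_i\,.
\]

Let $X_j$ be the action fields of an orthonormal basis of the Lie algebra of $G$. For a smooth positive invariant function $b$, define a smooth metric $h^b$ on $S^{n-1}$ through its inverse:
\begin{equation}\label{eq:cometric}
(h^b)^{-1}:=h^{-1}+b^{-2}\sum_jX_j\otimes X_j\,.
\end{equation}
On the principal part,
\[
h^b=dt^2+\sum_ia_i^2\bar h_i\,,\qquad a_i=m(s_i,b)\,,\qquad m(x,y):=(x^{-2}+y^{-2})^{-1/2}\,.
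\]
For constant $b$ this is a Cheeger deformation of $h$, so it has positive sectional curvature \cite{Cheeger}.

Let $\kappa>0$ be a small constant, fixed in Step 2. Let $\phi$ be a smooth positive even function with $\phi(x)=|x|$ for $|x|\ge2/\kappa$. We consider
\[
b=\eps+\ell\eps\,\phi(\psi/\eps)\,,\qquad\eps>0\,,\quad0\le\ell\le\kappa/2\,.
\]

\smallskip
\emph{Step 2: the region $\psi\ge2\eps/\kappa$.} Here $b=\eps+\ell\psi\le\kappa\psi\le\kappa s_i$. Put $\vartheta_i:=a_i^2/s_i^2\in(0,\kappa^2]$, so that $a_i^2/b^2=1-\vartheta_i$. We have
\[
\frac{a_i'}{a_i}=\vartheta_i\frac{s_i'}{s_i}+(1-\vartheta_i)\frac{b'}b\,,\qquad\text{and hence}\qquad\Big|\frac{a_i'}{a_i}\Big|\le\frac{4\kappa^3+\ell}b\le\frac{5\kappa}b\,.
\]
The function $m$ is concave. Therefore
\[
-\frac{a_i''}{a_i}\ge\vartheta_i+(1-\vartheta_i)\frac{k^2\ell\psi}b\ge\vartheta_i+(1-\vartheta_i)\ell\,,
\]
which is positive and at least $\ell$.

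The radial Ricci curvature is a sum of the terms $-a_i''/a_i$. The mixed terms vanish, because the principal isotropy group fixes no nonzero vector tangent to the orbit. The tangential block is the sum of the Ricci tensor of the orbit, the diagonal matrix with entries $-a_i''/a_i$, and a quadratic expression in the $a_j'/a_j$.

After scaling by $b^{-2}$, the orbit metric is an invariant metric within $O(\kappa^2)$ of $\bar h$. So the tangential block is at least $(c-C\kappa^2)/b^2$. We fix $\kappa$ so that $C\kappa^2\le c/2$. Then $\Ric>0$ in this region, and $\Ric\ge c\ell$.

\smallskip
\emph{Step 3: the region $\psi\le2\eps/\kappa$.} For small $\eps$ it consists of two disc bundles around the singular orbits. Pull back $\eps^{-2}h^b$ by the fibrewise dilation by $\eps$, and let $(\eps,\ell)\to0$.

The fields $X_j$ are invariant under this dilation. The function $\eps/b$ converges smoothly to $1$, and $\eps^2h^{-1}$ converges smoothly to the Euclidean cometric of the fibres. By \eqref{eq:cometric}, the rescaled metrics converge smoothly, including at the zero section. Up to relabelling, the limit is
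\[
dt^2+a(t)^2\bar h_1+\sum_{i\ne1}\bar h_i\,,
\]
where $a=m(4t,1)$ if $n=5$, and $a=m(t,1)$ if $n\ge6$.

For $n\ge6$ this is the product of a positively curved disc and a round sphere, both of dimension at least two. For $n=5$ we have $-a''/a=48(1+16t^2)^{-2}$, and the Ricci eigenvalues are
\[
-a''/a\,,\qquad-a''/a+2a^2\,,\qquad4-2a^2\quad\text{(twice)}\,.
\]
They are positive since $a<1$. By compactness, there are $\eps_0,\ell_0>0$ such that $\Ric\ge c/\eps^2$ in this region whenever $\eps\le\eps_0$ and $\ell\le\ell_0$.

\smallskip
\emph{Step 4: the path.} First let $b$ be constant, with $b^{-2}$ increasing from $0$ to $\eps_0^{-2}$. Next keep $\eps=\eps_0$ and increase $\ell$ from $0$ to $\ell_0$. Finally keep $\ell=\ell_0$ and let $\eps\to0$. After a reparametrization, this is a smooth path. The first two parts are compact families with $\Ric>0$. On the last part $\Ric\ge c$, by Steps 2 and 3.

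As $\eps\to0$, the functions $a_i$ converge smoothly on $(0,\pi/k)$ to $m(s_i,\ell_0\psi)$. So the volumes have a positive limit. Since $a_i\le b\le C(\eps+\psi)$, the regions within distance $t_0$ of a singular orbit have diameter at most $C(\eps+t_0)$. Hence the Gromov--Hausdorff limit is $(0,\pi/k)\times O$ with one point added at each end.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NH}]
Rescale each metric of Proposition \ref{prop:path} to have the same small volume. Then $\Ric\ge n-2$ along the path, and $h_0$ is round of radius $\lambda<1$. The limit $Z$ is still homeomorphic to the suspension of $O$. By Theorem \ref{thm:realize}, both $C(S^{n-1}_\lambda)$ and $C(Z)$ are tangent cones at every point of a compact set of dimension $n-2$.

The first cone is homeomorphic to $\R^n$. The second has points with a neighbourhood homeomorphic to $\R\times C(O)$, at which the local homology in degree $j$ is $\tilde H_{j-2}(O)$. We have $H_1(O)\ne0$ for $n=5$ and $H_2(O)\ne0$ for $n\ge6$. So $C(Z)$ has nonzero local homology in a degree less than $n$, and it is not a manifold. The upper bound on $\dim_\haus\mathcal{NH}(X)$ follows from \eqref{eq:upper}.
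\end{proof}

\section{Proofs of Theorems \ref{thm:top} and \ref{thm:4d}}\label{sec:top}

In this section $n=4$, except in the last proof. We allow admissible spaces and bubbles to have finitely many orbifold points $\R^4/\{\pm1\}$ outside the charts, with $\Ric>0$ near them. Such points play no role in Sections \ref{sec:edges}--\ref{sec:insert}.

\subsection{Two bubbles}

\begin{lemma}\label{lem:caps}
For all small $\beta$ there are $\beta$-bubbles $N^1$ and $N^2$ with the following properties. The bubble $N^1$ is a manifold and contains the Hopf disc bundle over $S^2$. The bubble $N^2$ has exactly one orbifold point. In both, the set $K$ lies in the end.
\end{lemma}

\begin{proof}
Let $p\in\{1,2\}$, and let $S^2_+=\{(z_3,x)\in\mathbb C\times\R:|z_3|^2+x^2=1,\ x\ge0\}$. Let the circle act on the Riemannian product $S^3\times S^2_+$ by
\[
e^{i\theta}\cdot(z_1,z_2,z_3,x)=(e^{i\theta}z_1,e^{ip\theta}z_2,e^{i\theta}z_3,x)\,,
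\]
and let $Y$ be the quotient. For $p=1$ the action is free, and $Y$ is the Hopf disc bundle. For $p=2$ the only non-free orbit is $\{z_1=z_3=0\}$. Its isotropy group $\Z_2$ acts on the slice by $-1$.

We claim that $\Ric_Y>0$. By O'Neill's formula, it suffices to show that every nonzero horizontal vector $(X_1,X_2)$ lies in a horizontal plane that is positively curved in $S^3\times S^2_+$. The action field never vanishes on $S^3$. If $X_1\ne0$, we pair the vector with $(X_1',0)$, where $X_1'$ is orthogonal to the action field and independent of $X_1$. If $X_1=0$, we choose $X_2'$ independent of $X_2$ and complete it to a horizontal vector $(X_1',X_2')$. This proves the claim.

The boundary of $Y$ is totally geodesic. It is $S^3$ with a Cheeger deformation $h$ of the round metric. In particular, $h$ is joined to the round metric by a path of positively curved metrics. Multiply the metric of $Y$ by $e^{-2\delta x}$, with $\delta>0$ small. This preserves $\Ric>0$ and the boundary metric, and the second fundamental form becomes $\delta h$.

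Consider $dr^2+\varphi(r)^2h$ for $r\ge0$. We take $\varphi$ concave, with $\varphi(0)=1$, $\varphi''(0)<0$, $\varphi'(0)$ small compared with $\delta$, and $\varphi'=\kappa>0$ for large $r$. This metric has $\Ric\ge0$, and $\Ric>0$ near $r=0$. By Theorem \ref{thm:glue} we can attach it to $Y$. The resulting space has the end $C(\kappa^2h)$.

Normalize the path from $\kappa^2h$ to a round metric so that it has constant volume. If $\kappa$ is small, then $\Ric\ge2$ along it. Lemma \ref{lem:neck} then changes the end into $C(S^3_\lambda)$ for some $\lambda\in(0,1)$. For $\beta<\lambda^3$, we conclude by Proposition \ref{prop:open}(i).
\end{proof}

The orbifold points can be removed by gluing in the Eguchi--Hanson metric \cite{EH}, as in \cite{Anderson}.

\begin{lemma}\label{lem:EH}
Every closed admissible orbifold is a Gromov--Hausdorff limit of closed smooth manifolds with $\Ric\ge0$, with convergence of volumes.
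\end{lemma}

\begin{proof}
By Proposition \ref{prop:smooth}, it suffices to treat a small neighbourhood of an orbifold point. Let $g_0$ be the flat metric and $r$ the radius, in normal coordinates. Then $|\partial^j(g-g_0)|\le Cr^{2-j}$ for $j\le2$.

With the standard coframe $\sigma_1,\sigma_2,\sigma_3$ of the unit sphere, the Eguchi--Hanson metric on $T^*S^2$ is
\[
\Phi^{-1}dr^2+r^2(\Phi\sigma_1^2+\sigma_2^2+\sigma_3^2)\,,\qquad\Phi=1-a^4/r^4\,,\quad r\ge a\,.
\]
It is Ricci flat. The function $r$ is smooth, with $|dr|\le1$. The eigenvalues of $\Hess r$ are $\Phi'/2$, $\Phi'/2+\Phi/r$, $\Phi/r$ and $\Phi/r$. Thus $\Hess r\ge0$ and $\Delta r\ge3/r$.

Put $\varrho=a^{2/3}$. Let $g'$ be the Eguchi--Hanson metric for $r\le\varrho$ and $g$ for $r\ge2\varrho$, interpolated by a cutoff in between. Then $|\partial^j(g'-g_0)|\le Cr^{2-j}$ for $r\ge\varrho$, uniformly in $a$. In particular, $|\Ric_{g'}|\le C$, $\Hess r\ge-Cr$ and $\Delta r\ge3/r-Cr$ in this range.

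Fix a small $r_1$. Let $\chi(r)$ be a cutoff equal to $1$ for $r\le r_1$ and to $0$ for $r\ge2r_1$, and put $g'':=e^{-2\delta\chi r}g'$. By \eqref{eq:conf},
\[
\Ric_{g''}\ge\Ric_{g'}+\frac{2\delta}r\,g'\qquad\text{for }r\le r_1\,.
\]
On $\{r_1\le r\le2r_1\}$ we have $\Ric_{g''}>0$ if $\delta$ is small. On $\{2\varrho\le r\le r_1\}$ we have $\Ric_{g'}=\Ric_g>0$. On $\{r\le2\varrho\}$ the term $2\delta/r$ dominates if $a$ is small in terms of $\delta$. Letting $a\to0$ and then $\delta\to0$ gives the claim.
\end{proof}

\subsection{The limit space}

Fix a small $\beta$ and let $N$ be $N^1$ or $N^2$. Let $(M,g)$ be the sphere of Remark \ref{rem:start}, and let $K_0$ be a closed disc in the edge of its patch. We apply Proposition \ref{prop:insert} with $\eta=1/2$ and $\eps=1/10$.

Enumerate a countable dense subset of the interior of $K_0$. Inductively, let $x_i$ be the first of its points that is not in the closed balls $\bar B_{\varrho_j}(x_j)$, $j<i$. Choose $\varrho_i\le2^{-i}$ so small that these closed balls are disjoint and, all together, cover less than half of the area of $K_0$.

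Let $F\subset K_0$ be the compact set of accumulation points of $(x_i)$. It is disjoint from the open balls $B_{\varrho_i}(x_i)$. The closed balls cover the dense subset and their radii tend to zero. Hence $F$ contains every point of $K_0$ outside the closed balls, and so it has positive area.

Put $r_i:=c_02^{-i}\varrho_i$, with $c_0$ small. Let $(X_j,\dist_j)$ be obtained from $(M,g^\sharp)$ by replacing $B_i=B_{r_i}(x_i)$ with $B_i'$ for $i\le j$. Let $X$ be the set obtained by making all the replacements.

By Proposition \ref{prop:insert}(ii), the $i$-th replacement changes distances by at most $Cr_i$. To see this, modify a curve between its first entry into and its last exit from the $i$-th region. Since $\sum_ir_i<\infty$, the distances $\dist_j$ converge to a pseudodistance $\dist$ on $X$, and $X_j\to X$ in the Gromov--Hausdorff sense.

Near any point outside $F$, the space $X$ is isometric to $X_j$ for large $j$. For $x\in F$ and $q\in B_i'$ we have $|x-\pi q|\ge\varrho_i/2\ge r_i/c_0$. Thus, if $c_0$ is small, Proposition \ref{prop:insert}(iii) gives
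\begin{equation}\label{eq:bilip}
c|x-\pi q|\le\dist(x,q)\le C|x-\pi q|
\end{equation}
for all $x\in F$ and all $q\in X$ with $\pi q$ near $K_0$, while the other points $q$ stay at a definite distance from $F$. In particular, $\dist$ is a distance. The space $X$ is compact, because $\diam B_i'\to0$. We record three properties of $X$.

\begin{itemize}
\item[(a)] $X$ is a limit without collapse of closed manifolds with $\Ric\ge0$. This follows from Lemma \ref{lem:EH} and a diagonal argument, since the $X_j$ have bounded diameter and share a fixed open set.
\item[(b)] $\haus^2(F)>0$, and every neighbourhood of a point of $F$ contains infinitely many cores. Both facts follow from \eqref{eq:bilip}.
\item[(c)] At each $x\in F$ the tangent cone is unique and equal to $\R^2\times C(S^1_\beta)$.
\end{itemize}

To prove (c), suppose that $B_i$ meets the Euclidean ball $B_\varrho(x)$. Since $|x-x_i|\ge\varrho_i$, we have $\varrho_i-r_i\le\varrho$. Hence $r_i\le2^{1-i}\varrho$, and the least such $i$ tends to infinity as $\varrho\to0$. So the radii $r_i$ of these balls add up to $o(\varrho)$.

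By \eqref{eq:bilip}, only these replacements affect distances in a ball of radius $c\varrho$ about $x$. The balls of radius $c\varrho$ in $X$ and in $(M,g^\sharp)$ are therefore $o(\varrho)$-close. The metric $g^\sharp$ is given by an edge pair with $w(x)=\log\beta$, and (c) follows.

\begin{proof}[Proof of Theorem \ref{thm:4d}]
Take $N=N^2$. Each core contains a point with tangent cone $\R^4/\{\pm1\}=C(\mathbb{RP}^3)$. By (b), these points accumulate at every point of $F$, and $\haus^2(F)>0$. The theorem follows from (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
Take $N=N^1$, and consider the product $X\times T^{n-4}$ with a flat torus. By (a), it is a limit without collapse of closed $n$-manifolds with $\Ric\ge0$. Each point of $X\setminus F$ is either smooth or lies on the edge of an admissible space. Together with (c), this proves (i).

By (b), every neighbourhood of a point of $F\times T^{n-4}$ contains the product of an open Hopf disc bundle with an open $(n-4)$-ball. This product has $w_2\ne0$, because the zero section has odd self-intersection in the disc bundle. Stiefel--Whitney classes of manifolds are topological invariants, so the product is not homeomorphic to an open subset of $\R^n$. Hence
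\[
F\times T^{n-4}\subset\mathcal S_{\rm top}(X\times T^{n-4})\,.
\]
By \eqref{eq:bilip}, $F$ is biLipschitz to a planar set of positive area. Thus $\haus^{n-2}(F\times T^{n-4})>0$, which proves (ii).
\end{proof}

\end{document}
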